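# Resurgence and Borel summability of topological recursion for $\mathfrak{sl}_2$ spectral curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi$ be a quadratic differential with simple zeros and no simple poles on a compact Riemann surface of any genus. We prove that the topological recursion free energy of the spectral curve $\lambda^2=\varphi$ is resurgent, and we compute all its Stokes automorphisms. For generic $\varphi$ they are given by the dilogarithm formula conjectured by Iwaki and Mariño, and the Stokes constants are the BPS indices of $\varphi$. If $\varphi$ has a pole, the free energy is Borel summable in every direction without saddle connections. We deduce the convergence of Iwaki's Fourier series for the Painlevé I tau function, and the exact large genus asymptotics of $F_g$.

## 1. Introduction and results

### 1.1 Previous work

Marchal and Orantin [MO] showed that topological recursion on genus zero spectral curves computes formal tau functions of $\mathfrak{sl}_2$ isomonodromic systems. They left Borel summability aside, and asked about general fibres of the Hitchin system and general base curves. For spectral curves of higher genus over $\mathbb P^1$, the formal theory now exists [Iw, EGMO]. It uses the theta series of [EM], whose KP integrability is proved in [ABDKS].

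Much less is known analytically.

- For general spectral curves the best result is the bound $|F_g|\le C^g(2g)!$ of Borot, Eynard and Giacchetto [BEG].
- Borel summability is known for special curves of genus zero. These include the curves of hypergeometric type [IK] and those of the zero-parameter Painlevé solutions [P6].
- The general resurgent structure was conjectured by Gu and Mariño [GM] and by Iwaki and Mariño [IM]. Even for the elliptic curve of Painlevé I, summability is an explicit assumption in [IT]. The survey [Gu] lists a general proof as open.

We prove summability, resurgence and the Stokes formula for rank two spectral curves. Higher rank curves and mirror curves in $(\mathbb C^*)^2$ are not treated.

### 1.2 Setting

Let $C$ be a compact connected Riemann surface. Let $\varphi$ be a meromorphic quadratic differential on $C$ with at least one zero. Assume that all zeros are simple and that all poles, if any, have order at least $2$.

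Let $\pi:\Sigma\to C$ be the smooth double cover on which $\lambda=\sqrt\varphi$ is defined, with involution $\sigma$ and genus $\hat g$. Let $\mathcal R\subset\Sigma$ be the set of points over the zeros. Let $\Sigma^\circ$ be the complement of the poles of $\lambda$. Lengths refer to the complete flat metric $|\lambda|$ on $\Sigma^\circ$.

Fix a symplectic basis $A_j,B_j$ of $H_1(\Sigma,\mathbb Z)$. It determines normalized holomorphic forms $v$, a period matrix $\Pi$ and a Bergman kernel $\omega_{0,2}$. Let $\omega_{g,n}$ be the Eynard–Orantin differentials [EO], with $\omega_{0,1}=\lambda$, residues at $\mathcal R$, and recursion kernel $\frac1{4\lambda(p)}\int_{\sigma p}^p\omega_{0,2}(p_0,\cdot)$. These are the conventions of [Iw, BEG]. Put
$$F_g=\frac1{2-2g}\sum_{a\in\mathcal R}\operatorname*{Res}_{p=a}\Big(\int_a^p\lambda\Big)\omega_{g,1}(p),\qquad \tilde F=\sum_{g\ge2}F_g\hbar^{2g-2}.$$
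For $\chi=(\alpha,\beta)\in\mathbb C^{2\hat g}$, the theta series of [EM] is
$$\tilde\tau(\chi)=\sum_{k\in\mathbb Z^{\hat g}+\alpha}e^{i\pi k\cdot\Pi k+2\pi ik\cdot\beta}\exp\Big(\tilde F+\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\oint_{k\cdot B}\!\cdots\oint_{k\cdot B}\omega_{g,n}\Big).$$
This is a power series in $\hbar$ whose coefficients are entire in $\chi$. Its constant term is the theta constant $\Theta[\chi](0)$, and
$$e^{\tilde F}=\int_{[0,1]^{\hat g}}\tilde\tau(0,\beta)\,d\beta.\tag{1}$$

For $\tilde f=\sum f_n\hbar^n$, define the Borel transform and the truncated Laplace transform by
$$\hat f(\xi)=\sum f_n\frac{\xi^n}{n!},\qquad \mathcal L^T\tilde f=\frac1\hbar\int_0^Te^{-\xi/\hbar}\hat f(\xi)\,d\xi .$$
The Borel sum $\mathcal L_\theta\tilde f$ is the case $T=e^{i\theta}\infty$.

A *trajectory of phase* $\theta$ is an oriented curve in $\Sigma^\circ$ along which $e^{-i\theta}\lambda>0$. Three of them, the *prongs*, leave each $a\in\mathcal R$. For a prong $e$, let $e^+$ and $e^-$ be the next and the previous prong at the same point, in the counterclockwise order of their projections to $C$.

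If $e$ ends in $\mathcal R$, then $\sigma e$ reversed is another prong $\bar e$. The pair $s=\{e,\bar e\}$ is a *saddle connection* of phase $\theta$. Put
$$\gamma_s=e+\bar e\in H_1(\Sigma^\circ,\mathbb Z),\qquad Z_s=\oint_{\gamma_s}\lambda .$$
Put $\epsilon_s=-1$ if $s$ is closed, that is, its endpoints coincide, and $\epsilon_s=1$ otherwise. Reversing $s$ gives a saddle connection of phase $\theta+\pi$ with period $-Z_s$. There are finitely many saddle connections of bounded length, so the set
$$\Lambda_\ell=\{Z_{s_1}+\dots+Z_{s_r}:\ r\ge1,\ |Z_{s_1}|+\dots+|Z_{s_r}|\le\ell\}$$
is finite. Here the $s_i$ have arbitrary phases.

### 1.3 Main results

**Theorem A (resurgence).** *The Borel transforms of $\tilde F$ and $\tilde\tau(\chi)$ converge near $0$ and are holomorphic on $\mathbb C\setminus\bigcup_s[1,\infty)Z_s$. They continue analytically along every Lipschitz path from $0$ whose position after length $\ell$ is never in $\Lambda_\ell$. The continuations of $\hat\tau$ are entire in $\chi$.*

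**Theorem B (summability).** *Suppose that $\varphi$ has a pole and no saddle connection of phase $\theta$.*

1. *$\tilde F$ and $\tilde\tau$ are Borel summable in direction $\theta$.*
2. *$\mathcal L_\theta\tilde\tau$ converges for all $\chi$ and all $\hbar$ with $\operatorname{Re}(e^{i\theta}/\hbar)>0$, and is entire in $\chi$. Where $\Theta[\chi](0)\ne0$, it is given by the Fredholm determinant formula (7).*
3. *Each series $\sum_g\hbar^{2g-2+n}\omega_{g,n}(p_1,\dots,p_n)$, summed over $2g-2+n>0$, is Borel summable in direction $\theta$ if the $p_i\in\Sigma^\circ$ avoid the prongs of phase $\theta$ and their $\sigma$-images.*

Now fix any phase $\theta$. For $\gamma\in H_1(\Sigma^\circ,\mathbb Z)$ with period $Z_\gamma$ and with image $m\cdot A+n\cdot B$ in $H_1(\Sigma,\mathbb Z)$, put
$$X_\gamma=(-1)^{m\cdot n}\exp\big(-Z_\gamma/\hbar-2\pi i(m\cdot\alpha-n\cdot\beta)\big).$$
For a saddle connection $s=\{e,\bar e\}$ of phase $\theta$, put $X_e=X_{\bar e}=X_s=\epsilon_sX_{\gamma_s}$. For the other prongs put $X_e=0$. When the $X_s$ are small, the equations
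$$b_{e^+}=1-X_e\,b_{\bar e},\qquad Q_e=1-X_e\,b_e\,b_{\bar e}\tag{2}$$
define convergent power series $b_e$ and $Q_s=Q_e=Q_{\bar e}$ in the $X_s$, with constant term $1$. Define
$$\chi^+=\chi-\frac1{2\pi i}\sum_s(n_s,m_s)\log Q_s,\qquad W=\int_0^\hbar\Big(2\pi i\,\beta^+\!\cdot d\alpha^++\frac1{2\pi i}\sum_s\frac{Z_s}\hbar\,d\log Q_s\Big).\tag{3}$$
The integral is radial in $\hbar$, with $\chi$ fixed.

**Theorem C (Stokes automorphism).** *Let $R>0$, and let $T_\pm=Re^{i(\theta\pm\varepsilon)}$ with $\varepsilon>0$ small. As $\hbar\to0$ with $\arg\hbar=\theta$, locally uniformly in $\chi$,*
$$\mathcal L^{T_-}\tilde\tau(\chi)=e^{-W}\,\mathcal L^{T_+}\tilde\tau(\chi^+)+O\big(e^{-R/(2|\hbar|)}\big).$$

Since $R$ is arbitrary, this determines Écalle's Stokes automorphism at every exponential order.

**The dilogarithm formula.** For generic $\varphi$, the classes of a given phase are positive multiples $\gamma_s=d_s\gamma$ of one class $\gamma$. Following Gaiotto, Moore and Neitzke [GMN], the BPS indices $\Omega$ are defined by
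$$\prod_sQ_s^{d_s}=\prod_{d\ge1}(1-X_\gamma^d)^{d\,\Omega(d\gamma)}.$$
Put $h=\sum_d d\,\Omega(d\gamma)\log(1-X_\gamma^d)$ and $H=\sum_d\Omega(d\gamma)\operatorname{Li}_2(X_\gamma^d)$. Since $dH=h\,d(Z_\gamma/\hbar)$, formula (3) integrates to
$$\chi^+=\chi-\frac{(n,m)\,h}{2\pi i},\qquad -W=\frac1{2\pi i}\Big[H-\Big(\frac{Z_\gamma}\hbar-2\pi i\,n\cdot\beta\Big)h-\frac{m\cdot n}2h^2\Big].\tag{4}$$

Suppose $s$ shares no endpoint with another saddle connection of its phase. Then (2) gives $Q_s=(1-X_{\gamma_s})^{\epsilon_s}$, so $s$ contributes $\epsilon_s$ to $\Omega(\gamma_s)$. A cylinder bounded by two such closed saddle connections has $\Omega=-2$. The values $1$ and $-2$ are the Donaldson–Thomas invariants of [BS], and $-1$ is the value in [IK].

**Painlevé I.** Take $\varphi=(4x^3+2tx+u(t,\nu))\,dx^2$, with $u$ fixed by $\oint_A\lambda=2\pi i\nu$. Let $\mathcal Z=\exp\sum_{g\ge0}\hbar^{2g-2}F_g$. Iwaki's formal tau function [Iw] is
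$$\tau_{\rm I}(\nu,\rho)=\sum_{k\in\mathbb Z}e^{2\pi ik\rho/\hbar}\mathcal Z(t,\nu+k\hbar)=e^{F_0/\hbar^2+F_1}\,\tilde\tau(0,\beta),\qquad \beta=\frac1\hbar\Big(\rho+\frac{\partial_\nu F_0}{2\pi i}\Big).$$
For a single saddle connection of class $B$ we have $X_B=e^{2\pi i\rho/\hbar}$ and $\tau_{\rm I}(\nu+\hbar\alpha,\rho)=X_B^{-\alpha}e^{F_0/\hbar^2+F_1}\tilde\tau(\alpha,\beta)$. So (4) becomes
$$\tau_{\rm I}(\nu,\rho)\longmapsto e^{\operatorname{Li}_2(X_B)/2\pi i}\ \tau_{\rm I}\Big(\nu-\frac\hbar{2\pi i}\log(1-X_B),\ \rho\Big).$$
This is the formula conjectured in [IM].

**Corollary D.** *Suppose the Painlevé I curve has no saddle connection of phase $\theta$. In each $\mathcal Z(t,\nu+k\hbar)$, replace the power series factor by its Borel sum. Then the Fourier series for $\tau_{\rm I}$ converges for all $\rho\in\mathbb C$ and all $\hbar$ with $\operatorname{Re}(e^{i\theta}/\hbar)>0$. Its sum solves the bilinear Painlevé I equation $\hbar^4D_t^4\,\tau\cdot\tau+2t\tau^2=0$.*

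**Corollary E (large genus).** *Let $\varphi$ be as in §1.2. Suppose it has a unique shortest saddle connection $s$, up to reversal, and let $\gamma_s$ have image $m\cdot A+n\cdot B$. Then*
$$F_g=\epsilon_s(-1)^{m\cdot n}\,e^{i\pi n\cdot\Pi n}\,\frac{(2g-2)!}{2\pi^2Z_s^{2g-2}}\,\big(1+O(1/g)\big).$$

### 1.4 Method

We construct analytic functions asymptotic to $\tilde\tau$ as Fredholm determinants on the prongs. Such a determinant was proposed by Hao and Neitzke [HN]. They expected it to be a Borel sum and conjectured a dilogarithmic jump. We regularize it by dividing by an Airy operator (§2) and identify its expansion (§3). We compute its jump by a Malgrange-type variation formula, as in [BK] (§4). We then pass to the Borel plane (§§5–6). Truncating the prongs lets us handle dense sets of Stokes directions.

## 2. The determinant

In §§2–4, $\chi$ ranges over a compact set on which $\Theta[\chi](0)\neq0$. All estimates are uniform on that set.

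### 2.1 Kernel and weights

Let $E$ be the prime form. The Szegő kernel is
$$S(p,q)=\frac{\Theta[\chi](\int_q^pv)}{\Theta[\chi](0)\,E(p,q)}\sim\frac{\sqrt{dz(p)}\sqrt{dz(q)}}{z(p)-z(q)}.$$
In $p$ it is a section of a line bundle $\mathcal M_\chi$, and in $q$ it is a section of $K_\Sigma\otimes\mathcal M_\chi^{-1}$. The bundle $\mathcal M_\chi$ is the spin bundle of characteristic zero tensored with a flat bundle. Its sections have multipliers $e^{2\pi i\alpha_j}$ along $A_j$ and $e^{-2\pi i\beta_j}$ along $B_j$, and $H^0(\mathcal M_\chi)=0$ [Fa].

For a coordinate $z$, "the frame $\sqrt{dz}$" of $\mathcal M_\chi$ means $\sqrt{dz}$ times a flat frame. We use the quadratic form of a spin structure [Jo] in the following form. If $z$ is an annular coordinate around a simple closed curve of class $m\cdot A+n\cdot B$, then
$$\text{the frame }\sqrt{dz}\text{ has holonomy }(-1)^{m\cdot n}e^{-2\pi i(m\cdot\alpha-n\cdot\beta)}.\tag{5}$$

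Near $a\in\mathcal R$, put $w=\int_a\lambda=\frac23\zeta^3$. Then $\zeta$ is a coordinate, $\sigma\zeta=-\zeta$, and $\zeta^2$ is a coordinate on $C$. Given a path leaving $a$, continue $w$, $\zeta$ and the frame $\sqrt{d\zeta}$ along the path and along its $\sigma$-image. The *weight* of the path at a point $p$ is the map
$$N(p):\mathcal M_\chi|_{\sigma p}\to\mathcal M_\chi|_p,\qquad N(p)=-i\,e^{-2w(p)/\hbar}\ \text{ in these frames}.$$
Write $N_e$ for the weight of a prong $e$. "Above" a trajectory means on its left.

**Lemma 2.1.**

(a) *Along a saddle connection $s=\{e,\bar e\}$ we have $N_e(p)N_{\bar e}(\sigma p)=X_s$.*

(b) *Let $e$ be a prong at $a$, and suppose that $e'\in\{e^+,e^-\}$ belongs to a saddle connection. Continue $N_{\bar e'}$ past $a$ onto $e$, passing above $a$ if $e'=e^+$ and below $a$ if $e'=e^-$. The result is $-X_{e'}N_e$.*

*Proof.* In the frames $\sqrt{dw}$, each weight is a constant times $e^{-2w/\hbar}$. So the product in (a) is a constant $x_s$. Near $a$ we get $N_{\bar e'}(\zeta)=x_{e'}/N_{e'}(-\zeta)=ix_{e'}e^{-2w/\hbar}$. This is (b) with $x$ in place of $X$. It remains to prove $x_s=X_s$.

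Suppose $s$ is not closed. Then $\gamma_s$ is a simple closed curve. Choose an annular coordinate with $\sigma z=1/z$, so that the endpoints are $z=\pm1$. From $\zeta(1/z)=-\zeta(z)$ we get $(\zeta'(z)/\zeta'(1/z))^{1/2}=\pm1/z$ near $z=\pm1$. So, in the frame $\sqrt{dz}$, the two weights have prefactors $-i/z$ and $iz$. Their product is $1$. The exponentials multiply to $e^{-Z_s/\hbar}$, and the frame is carried once around $\gamma_s$. By (5), $x_s=X_{\gamma_s}$.

Suppose $s$ is closed, say $\bar e=e^+$. The trajectory just above $e$ is a simple closed curve $c$. By (b), continuation around $c$ multiplies $N_e$ by $-x_s$. Let $c'$ be $\sigma c$ reversed. Computing the same multiplier in the frames $\sqrt{dw}$ gives $X_cX_{c'}$, by (5); the two signs that distinguish $\sqrt{dw}$ from $\sqrt{dz}$ cancel. The curves $c$ and $c'$ are disjoint and $c+c'=\gamma_s$. Hence $-x_s=X_cX_{c'}=X_{\gamma_s}$. ∎

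### 2.2 The Airy operator

Parametrize three rays by $\zeta=e^{i\theta/3}e^{2\pi ij/3}r$, with $r>0$ and $j=0,1,2$. On $L^2(\mathbb R_+,dr)^3$, let $K_0$ be the operator with kernel
$$K_0(\zeta,\zeta')=\frac1{2\pi}\,\frac{e^{-(w+w')/\hbar}}{\zeta+\zeta'}\,d\zeta'.$$
It depends only on $\mu=\frac23e^{i\theta}/\hbar$. Multiplying $\mu$ by a positive number conjugates $K_0$ by a unitary dilation.

**Lemma 2.2.** *For $\operatorname{Re}\mu>0$, the operator $1+K_0$ is bounded and invertible. The differences $K_0(\mu)-K_0(\mu')$ are trace class and holomorphic in $\mu$. The function $\mu\operatorname{Tr}\big((1+K_0)^{-1}\partial_\mu K_0\big)$ is constant.*

*Proof.* Write $K_0=MkM$, where $M$ is multiplication by $e^{-\mu r^3}$. Diagonalizing the $\mathbb Z/3$ symmetry splits $k$ into three Mellin convolutions with kernels
$$(-1)^j\frac3{2\pi}\,\frac{r^{2-j}r'^{\,j}}{r^3+r'^3},\qquad j=0,1,2.$$
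Their symbols are $(-1)^j\big/\big(2\sin\frac\pi3(j+\frac12+iy)\big)$, $y\in\mathbb R$. For $j=0,2$ these are bounded and have positive real part. For $j=1$ the modulus is at most $\frac12$. Hence $\operatorname{Re}(1+K_0)\ge\frac12$ when $\mu>0$, and $1+K_0$ is invertible there.

Since $\zeta+\zeta'$ divides $r^3+r'^3$, the difference $K_0(\mu)-K_0(\mu')$ has a smooth, rapidly decaying kernel. So it is trace class. By the analytic Fredholm theorem, the set of $\mu$ where $1+K_0$ is not invertible is discrete. It is also invariant under positive dilations, so it is empty. The last function in the statement is holomorphic and dilation invariant, hence constant. ∎

### 2.3 Networks

A *network* of phase $\theta$ assigns to each prong of phase $\theta$ a piecewise straight path in $\Sigma^\circ$, called a *line*. Each line starts along its prong and never returns to $\mathcal R$. The union $Y$ of the lines must satisfy $Y\cap\sigma Y=\mathcal R$. Lines may overlap. We use three kinds of network.

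- **(a)** The prongs cut at length $L$, where $\theta$ is *$L$-regular*. This means that no saddle connection of phase $\theta$ has length at most $2L$. All but finitely many phases are $L$-regular.
- **(b)** The full prongs, when $\varphi$ has a pole and no saddle connection of phase $\theta$. In this case every prong tends to a pole, and the projected prongs cut $C$ into finitely many strips and half-planes. This picture persists under small changes of $\theta$, and of $\varphi$ with the same pole orders [BS].
- **(c)** The bent networks of §4. Their lines have finitely many corners and are almost horizontal, apart from a short final segment. They stay in a compact subset of $\Sigma^\circ$, at positive distance from $\sigma Y$ outside any neighbourhood of $\mathcal R$. For these we take $|\arg\hbar|\le\pi/4$.

Parametrize each line by $r$, where $\frac23r^3$ is arclength. On $L^2(\mathbb R_+)^{3|\mathcal R|}$ define, in the frames $\sqrt{d\zeta}$,
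$$K(p,q)=-\frac1{2\pi}\,e^{-w(p)/\hbar}\,S(\sigma p,q)\,e^{-w(q)/\hbar}\,d\zeta(q),\tag{6}$$
extended by zero beyond the ends of finite lines. This is $\frac1{2\pi i}S(\sigma p,q)N(q)$ with the exponential split symmetrically. From now on $K_0$ denotes the direct sum of one Airy operator for each $a\in\mathcal R$.

**Lemma 2.3.** *Let $\hbar\to0$ in a closed subsector of $|\arg\hbar-\theta|<\pi/2$. Then $K-K_0$ is trace class and holomorphic in $(\chi,\hbar)$, and $\|K-K_0\|_1=O(|\hbar|^{1/3})$. Deleting the parts of the lines beyond length $\ell$ changes $K$ by $O(e^{-c\ell/|\hbar|})$ in trace norm, where $c>0$ depends only on the subsector. For types (a) and (b), $K-K_0$ is trace class and holomorphic on the whole half-plane.*

*Proof.* If $p$ and $q$ lie on lines from the same $a$, then $-S(\sigma p,q)$ equals $1/(\zeta(p)+\zeta(q))$ plus a function holomorphic near $(a,a)$. There is no other singularity, because $Y\cap\sigma Y=\mathcal R$. So the kernel of $K-K_0$ is piecewise smooth.

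We next bound its growth, ignoring the exponential factors in (6). For type (c), the kernel and its first derivatives grow at most exponentially in arclength, through the holonomy of the frames.

For type (b) the growth is polynomial. To see this, let $z$ be a coordinate centred at a pole, so that $|dz/dw|\le C|z|$. Suppose that $Y$ and $\sigma Y$ both approach this pole. Then $e^{-i\theta}w\to+\infty$ along $Y$ and $e^{-i\theta}w\to-\infty$ along $\sigma Y$. So the pole of $\lambda$ is not simple, and the asymptotic directions differ. This gives
$$|z(\sigma p)-z(q)|\ge c\,(|z(\sigma p)|+|z(q)|).$$
Hence $S(\sigma p,q)$ is bounded near the poles in the frames $\sqrt{dw}$. The same holds in flat neighbourhoods of fixed radius, which bounds the derivatives. These bounds are locally uniform in $\theta$ and $\varphi$.

A kernel $k(r,r')$, with $r$ in an interval of length at most $1$, has trace norm at most $C(\|k\|_{L^2}+\|\partial_rk\|_{L^2})$. Substitute $r\to|\hbar|^{1/3}r$. This produces a factor $|\hbar|^{1/3}$, and bounds the exponential factors by $e^{-c(r^3+r'^3)}$. Summing over intervals gives all the claims. ∎

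Define
$$\tau(Y;\chi,\hbar)=\Theta[\chi](0)\,\det\big[(1+K)(1+K_0)^{-1}\big].\tag{7}$$
By Lemmas 2.2 and 2.3, $\tau(Y)\to\Theta[\chi](0)$ as $\hbar\to0$, and $1+K$ is invertible for small $\hbar$. We write $\tau_\theta^L$ and $\tau_\theta^\infty$ for types (a) and (b). They do not depend on the choices of $\zeta$ and of the frames, so they are $2\pi$-periodic in $\theta$.

**Lemma 2.4.**

(i) *Let $I$ be a compact interval of $L$-regular phases. Suppose $|\arg\hbar-\vartheta|\le\psi<\pi/2$ for all $\vartheta\in I$. Then $\tau^L_\theta-\tau^L_{\theta'}=O(e^{-cL/|\hbar|})$ for $\theta,\theta'\in I$, with $c=c(\psi)>0$. Also, $\tau^\infty_\theta$ is locally constant in $\theta$.*

(ii) *For small $\hbar$, $\tau(Y)$ is unchanged by a homotopy through networks with finite lines that fixes the endpoints and initial segments.*

*Proof.* (i) Write the lines as $\zeta=\kappa e^{2\pi ij/3}r$. The determinant is holomorphic in $\kappa$. For $L=\infty$ it is invariant under positive dilations of $\kappa$, hence constant.

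For finite $L$, replace the sharp cutoff by a smooth one located between lengths $L/2$ and $L$. This costs $O(e^{-cL/|\hbar|})$. A positive dilation of $\kappa$ is now equivalent to a dilation of the cutoff. So the derivative $\kappa\partial_\kappa$ of the determinant is $O(e^{-cL/|\hbar|})$. Integrate along $|\kappa|=1$.

(ii) Let $Y_0$ consist of the fixed initial segments. By the Schur complement formula, $\tau(Y)/\tau(Y_0)$ is a Fredholm determinant on $Y\setminus Y_0$. Its kernel is $K$ minus a double integral over $Y_0$. It is holomorphic in $p,q$ as long as $p,q\notin\sigma Y_0$ and $\sigma p\ne q$. Apply Cauchy's theorem to each term of the Fredholm series. ∎

## 3. The asymptotic expansion

**Proposition 3.1.** *As $\hbar\to0$ with $\arg\hbar=\theta$, we have $\tau_\theta^L\sim\tilde\tau$.*

*Proof.* Rotating $\lambda$ and $\hbar$ together, we may assume $\theta=0$.

**Step 1: reduction to a formal determinant.** Near $(a,a')\in\mathcal R^2$, write
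$$S(p,q)=\frac{\delta_{aa'}}{\zeta(p)-\zeta(q)}+\sum_{i,j\ge0}\mathbf S_{ai,a'j}\,\zeta(p)^i\zeta(q)^j .$$
The terms with $i+j<n$ give a finite rank approximation of $K-K_0$. By the proof of Lemma 2.3, the error is $O(\hbar^{(n+1)/3})$ in trace norm. So the determinant in (7) is asymptotic to $\det(1+\mathbf S\mathbf A)$, where $\mathbf A$ has one block for each $a$, with entries
$$\mathbf A_{ji}=-\frac1{2\pi}\int\zeta^je^{-w/\hbar}\,(1+K_0)^{-1}\big[e^{-w/\hbar}(-\zeta)^i\big]\,d\zeta .$$
The integral is over the three rays, and $\mathbf A_{ji}$ is a constant times $\hbar^{(i+j+1)/3}$.

**Step 2: identification of $\mathbf A$.** By Lemma 2.2, the equation
$$f_i(\zeta)=\zeta^i+\frac1{2\pi}\int\frac{e^{-2w'/\hbar}f_i(-\zeta')}{\zeta-\zeta'}\,d\zeta'$$
has a unique solution with $e^{-w/\hbar}f_i(-\zeta)\in L^2$ on the rays. At infinity, $f_i\sim\zeta^i-\sum_j\mathbf A_{ji}\zeta^{-j-1}$.

By scaling, take $\hbar=1$. For $|\arg u|<\pi/3$ and $j=0,1$, put
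$$\psi_j(-u)=2\sqrt{\pi u}\;e^{2u^3/3}\operatorname{Ai}^{(j)}(u^2).$$
Extend these by $\psi_j(e^{2\pi i/3}\zeta)=e^{2\pi ij/3}\psi_j(\zeta)$. The identity $\operatorname{Ai}(xe^{\mp2\pi i/3})=\frac12e^{\mp\pi i/3}(\operatorname{Ai}x\pm i\operatorname{Bi}x)$ shows that the jump of $\psi_j$ across each ray, left minus right, is $-ie^{-2w}\psi_j(-\zeta)$.

Each $\zeta^{2k}\psi_j$ is bounded near $0$ and asymptotic to $\zeta^{2k+j}$ at infinity. By Plemelj's formula and Liouville's theorem, it is a triangular linear combination of the $f_i$. Thus $\mathbf A$ gives the affine coordinates of the Airy point of the Sato Grassmannian.

Put $\Xi(\zeta)=\sum_{n\ge1}t_n\zeta^n$. The Sato tau function of this point is $\det(1+\mathbf S^t\mathbf A)$, where $\mathbf S^t$ is the Taylor matrix of $(e^{\Xi(\zeta)-\Xi(\zeta')}-1)/(\zeta-\zeta')$. By [Ko, KS] it is the Witten–Kontsevich function. In terms of topological recursion [EO] this says
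$$\det(1+\mathbf S^t\mathbf A)=Z^{\rm Ai}(t):=\exp\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\langle\Xi^{\otimes n},\omega^{\rm Ai}_{g,n}\rangle .\tag{8}$$
Here $\omega^{\rm Ai}_{g,n}$ belongs to the curve $\lambda=2\zeta^2d\zeta$, and $\langle\Xi,\omega\rangle=\operatorname{Res}\Xi\,\omega$ in each variable.

To check the normalization, note that $\omega^{\rm Ai}_{1,1}=-d\zeta/(16\zeta^4)$ and $\omega^{\rm Ai}_{0,3}=-\frac12\prod_i d\zeta_i/\zeta_i^2$. At $t_n=-\zeta^{-n}/n$, the right side of (8) is therefore $1+(\frac1{48}+\frac1{12})\hbar\zeta^{-3}+\cdots$. This agrees with $\psi_0\sim1+\frac5{48}\zeta^{-3}+\cdots$.

**Step 3: the graph sum.** Take one set of times $t^a$ for each $a\in\mathcal R$, and sum the pairing over $a$. Write the regular part of $\omega_{0,2}$ as $\omega^{\rm reg}=\sum_{i,j\ge1}\mathbf B_{ai,a'j}\,d(\zeta^i)\,d(\zeta'^j)$, and put
$$\mathcal G=\exp\Big(\tfrac12\sum\mathbf B_{ai,a'j}\,\partial_{t^a_i}\partial_{t_j^{a'}}\Big).$$
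The graph sum formula [Ey, DOSS] expresses $\omega_{g,n}$, for $n\ge1$, through Airy vertices and $\mathbf B$ edges. Since $\lambda=2\zeta^2d\zeta$ exactly, it reads
$$\mathcal G\prod_aZ^{\rm Ai}(t^a)=\exp\Big(\sum_{g\ge2}c_g\hbar^{2g-2}+\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\langle\Xi^{\otimes n},\omega_{g,n}\rangle\Big),\tag{9}$$
where $c_g$ is the sum over graphs without leaves.

The dilaton equation is $(\hbar\partial_\hbar+\frac2{3\hbar}\partial_{t_3}+\frac1{24})Z^{\rm Ai}=0$. The corresponding operator for the product commutes with $\mathcal G$. Applying it to (9) at $t=0$ gives $(2g-2)c_g+\sum_a\operatorname{Res}_aw\,\omega_{g,1}=0$. So $c_g=F_g$.

**Step 4: Fay's identity.** Expand
$$\det(1+\mathbf S\mathbf A)=\sum_{M\ge0}\frac1{M!}\,\big\langle\!\big\langle\det S(p_l,q_{l'})_{l,l'\le M}\big\rangle\!\big\rangle .$$
The bracket places each pair $(p_l,q_l)$ near a common $a$, sums over $a$, and sends $\zeta(p_l)^i\zeta(q_l)^j$ to $\mathbf A_{ji}$. It kills monomials with a negative exponent. Each variable occurs in exactly one factor of each term of the determinant. So the polar part of $S$, expanded in any fixed ordering of the radii, does not contribute.

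Let $\mathfrak d=\sum_l(p_l-q_l)$. Fay's identity [Fa, Cor. 2.19] and $\omega_{0,2}=d_pd_q\log E$ give
$$\Theta[\chi](0)\det S(p_l,q_{l'})=\Theta[\chi]\Big(\int_{\mathfrak d}v\Big)\,\exp\Big(\frac12\int_{\mathfrak d}\!\int_{\mathfrak d}\omega^{\rm reg}\Big)\,\det\frac{\delta_{a_la_{l'}}}{\zeta(p_l)-\zeta(q_{l'})}.$$
The product of the first two factors on the right equals
$$\sum_{k\in\mathbb Z^{\hat g}+\alpha}e^{i\pi k\cdot\Pi k+2\pi ik\cdot\beta}\,\Big[\mathcal G\,e^{\sum_l(\Xi(p_l)-\Xi(q_l))}\Big]_{d\Xi=2\pi i\,k\cdot v}.$$
Apply the bracket, sum over $M$ and use (8). This gives
$$\Theta[\chi](0)\det(1+\mathbf S\mathbf A)=\sum_ke^{i\pi k\cdot\Pi k+2\pi ik\cdot\beta}\Big[\mathcal G\prod_aZ^{\rm Ai}(t^a)\Big]_{d\Xi=2\pi i\,k\cdot v}.$$

Finally, $2\pi i\,k\cdot v=\oint_{k\cdot B}\omega_{0,2}$, and each stable $\omega_{g,n}$ has the projection property
$$\omega(p)=\sum_a\operatorname*{Res}_{q=a}\Big(\int_a^q\omega_{0,2}(p,\cdot)\Big)\omega(q)\tag{10}$$
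in every variable. So the pairing with $\Xi$ is $\oint_{k\cdot B}$, and (9) gives $\tilde\tau$. ∎

## 4. Crossing a Stokes direction

**Proposition 4.1.** *Fix $\theta$ and $L$, and let $\eta>0$ be small. For $|\arg\hbar-\theta|\le\pi/4$ and an absolute constant $c>0$,*
$$\tau^L_{\theta-\eta}(\chi,\hbar)=e^{-W}\,\tau^L_{\theta+\eta}(\chi^+,\hbar)+O(e^{-cL/|\hbar|}).$$

We take $\theta=0$ and $\hbar$ small. We first replace the two straight networks by bent ones, for which the identity is exact.

### 4.1 Bent networks

Let $\Gamma\subset C$ be the finite graph formed by the saddle connections of phase $0$ and the initial segments of length $L$ of the other prongs. Orient $\pi^{-1}\Gamma$ by $\lambda>0$. Thin open collars above and below $\pi^{-1}\Gamma$ are disjoint, and $\sigma$ exchanges them. Choose $\eta$ so that $L\sin\eta$ is less than their width. Then choose $\delta>0$ so that $\delta/\sin\eta$ is less than a third of the length of every edge.

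Define networks $Y_\pm$ as follows. Each line leaves $\mathcal R$ with phase $\pm\eta$ until it reaches height $\pm\delta$. It then runs horizontally in the collar, passing above the points of $\mathcal R$ for $Y_+$ and below them for $Y_-$. Either it winds forever around a cycle, or it arrives beside a free end of $\pi^{-1}\Gamma$. In the second case we join it vertically to that end.

Cut the lines of $Y_\pm$ at $\operatorname{Re}w=L\cos\eta$ and join them vertically to $w=Le^{\pm i\eta}$. The result is homotopic, inside the collar, to the straight network. By Lemmas 2.3 and 2.4(ii), $\tau(Y_\pm)=\tau^L_{\pm\eta}+O(e^{-cL/|\hbar|})$. So it suffices to prove
$$\tau(Y_+;\chi^+,\hbar)=e^{W}\,\tau(Y_-;\chi,\hbar).\tag{11}$$
Both networks project into a closed ribbon $\mathcal N$ of half-width $\delta$ around $\Gamma$. This ribbon contains no pole.

### 4.2 The Riemann–Hilbert problem

For either network, with its own characteristic, define $\Psi$ by
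$$\Psi(p,q)=S(p,q)-\frac1{2\pi i}\int_YS(p,p')\,N(p')\,\Psi(\sigma p',q).\tag{12}$$
For $p\in\sigma Y$ this is an equation with operator $1+K$, so it has a unique solution. Formula (12) then defines $\Psi$ for other $p$.

Regard $\Psi$ as a $2\times2$ matrix $\Psi(x,y)$ on $C\times C$, indexed by the sheets. By Plemelj's formula, $\Psi_{\rm left}=J\,\Psi_{\rm right}$ across $\pi(Y)$ in the variable $x$. Here $J=1+N$ is unipotent, and the weights of overlapping lines are added. In the variable $y$ the jump is right multiplication by $J^{-1}$. The densities in (12) are holomorphic, so $\Psi$ continues analytically across the open arcs from either side.

Let $x$ be a local coordinate on $C$. Call a matrix *flat* if it is constant in the frames $e^{-\int\lambda/\hbar}\sqrt{dx}$ on the two sheets. The jumps are flat.

**Local behaviour.** At a free end, $\Psi$ grows at most logarithmically, and the entry $\Psi(\sigma p,p)$ is holomorphic. At a junction of lines, the jumps have trivial monodromy.

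At a zero of $\varphi$, in the frames $e^{-w/\hbar}\sqrt{d\zeta}$, the three jumps multiply to
$$\begin{pmatrix}1&-i\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-i&1\end{pmatrix}\begin{pmatrix}1&-i\\0&1\end{pmatrix}=-i\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
This cancels the exchange of the sheets and the monodromy of $\sqrt{dx/d\zeta}$, where $x=\zeta^2$.

So near each junction or zero there is a piecewise flat frame in which $\Psi(x,y)-\frac1{x-y}$ is single valued and holomorphic on a product of punctured discs. The singularity is removable. Indeed, Cauchy integrals of $L^2$ densities have circle means $O(|\zeta|^{-1/2})$. At a zero this becomes $O(|x|^{-1/2})$ in the frame $\sqrt{dx}$, and at a junction the same bound holds directly. Hence all negative Laurent coefficients in $x$ vanish, and likewise in $y$.

**Uniqueness.** The jumps, the pole at $x=y$, logarithmic growth at the free ends and boundedness elsewhere characterize $\Psi$. Indeed, since $H^0(\mathcal M_\chi)=0$, the difference of two solutions is the Cauchy integral of its jumps. So it gives an element of $\ker(1+K)=0$.

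**The regular part.** In the frames $\sqrt{dx}$, write
$$\Psi(x,y)=\frac1{x-y}+\mathcal J(y)+O(x-y).$$
Then $\mathcal J$ is a matrix-valued one-form. Put $\mathcal A=\mathcal J+\operatorname{diag}(\lambda)/\hbar$. This is the regular part of $\Psi$ in the frames $e^{-\int\lambda/\hbar}\sqrt{dx}$. So $\mathcal A$ is bounded near junctions and zeros. If $\Psi$ is conjugated by a flat matrix, so is $\mathcal A$.

### 4.3 The two problems are equivalent

Realize the sections of $\mathcal M_{\chi^+}$ as sections of $\mathcal M_\chi$ with $f_{\rm left}=Q_s^{-1}f_{\rm right}$ across each $\gamma_s$. This changes the multipliers exactly as in (3). Both problems now live in $\mathcal M_\chi$, and the $+$ problem has additional diagonal jumps. In what follows, $N_e$ is the weight for $\mathcal M_\chi$.

By Lemma 2.1(b) and (2), the total weight of $Y_-$ along the middle of an edge $e$ is $b_eN_e$.

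**Claim.** *The total weight of $Y_+$ along the middle of $e$ is $(b_e/Q_e)N_e$.*

Label $e,e^+,e^-$ by $0,1,2$. Passing counterclockwise from a point $p$ just above $e$ to $\sigma p$, we cross three cuts, with factors $Q_1$, $Q_2^{-1}$ and $Q_0$. So the line that starts along $e$ has weight $N_e\,Q_2/(Q_0Q_1)$.

The other lines along $e$ arrive along $\overline{e^+}$. By Lemma 2.1(b), the total weights $y_eN_e$ therefore satisfy
$$y_0=\frac{Q_2}{Q_0Q_1}-X_1\,y_{\overline{e^+}} .$$
This linear system has a unique solution, since the $X_s$ are small. By (2), $X_1b_{\overline{e^+}}=1-b_2$. So $y=b/Q$ is the solution if
$$Q_2-b_0Q_1=(1-b_2)Q_0 .$$
Also by (2), $Q_j=1-b_j+b_jb_{j+1}$, with indices mod $3$. Hence both sides equal $(1-b_2)(1-b_0+b_0b_1)$. This proves the claim.

Now cross the ribbon at the middle of $e$, from right to left. Abbreviate $\mathsf n=b_eN_e$, $\bar{\mathsf n}=b_{\bar e}N_{\bar e}$ and $Q=Q_e$, with $\bar{\mathsf n}=0$ if $e$ has a free end. By Lemma 2.1(a), $Q=1-\mathsf n\bar{\mathsf n}$. The total jumps of the $+$ and $-$ problems are the two sides of the identity
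$$\begin{pmatrix}1&\mathsf n/Q\\0&1\end{pmatrix}\begin{pmatrix}Q^{-1}&0\\0&Q\end{pmatrix}\begin{pmatrix}1&0\\-\bar{\mathsf n}/Q&1\end{pmatrix}=\begin{pmatrix}1&0\\-\bar{\mathsf n}&1\end{pmatrix}\begin{pmatrix}1&\mathsf n\\0&1\end{pmatrix}.\tag{13}$$

Define a piecewise flat matrix $U$ by $U=1$ outside $\mathcal N$ and by
$$J_+=U_{\rm left}\,J_-\,U_{\rm right}^{-1}\tag{14}$$
across every arc. To see that $U$ is well defined, cut $\mathcal N$ across the middle of every edge. Each piece is a disc containing at most one zero. By (13), $U$ is consistent along the whole boundary of each piece. Junctions have trivial monodromy, so $U$ is single valued on the piece with its zero removed.

The matrix $U$ is bounded. By uniqueness,
$$\Psi_+(x,y)=U(x)\Psi_-(x,y)U(y)^{-1},\qquad\text{hence}\qquad\mathcal A_+=U\mathcal A_-U^{-1}.\tag{15}$$

### 4.4 The variation formula

Push the cuts $\gamma_s$ slightly off $\mathcal R$, inside the ribbon. They then meet $Y_+\cup\sigma Y_+$ transversally, and only on the slanted initial segments. This changes $U$ by piecewise constant diagonal matrices, so (14) and (15) still hold.

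Let a dot denote $\partial_\hbar$ at fixed $\chi$, computed in $\hbar$-independent frames of $\mathcal M_\chi$. Put $\chi^-=\chi$.

**Lemma 4.2.** *With the integral taken over all jump arcs,*
$$\partial_\hbar\log\tau(Y_\pm;\chi^\pm)=2\pi i\,\beta^\pm\!\cdot\dot\alpha^\pm+\frac1{2\pi i}\int\operatorname{tr}\big(\mathcal J_\pm J_\pm^{-1}\dot J_\pm\big)-\operatorname{Tr}\big((1+K_0)^{-1}\dot K_0\big).$$
*The integrand is the same on both sides of each arc.*

*Proof.* We must compute $\operatorname{Tr}((1+K)^{-1}\dot K)$ and $\partial_\hbar\log\Theta[\chi^\pm](0)$. Passing to the frames of $\mathcal M_\chi$ conjugates $K$ by a piecewise constant multiplier, which we may take equal to $1$ near $\mathcal R$. Its derivative times $K$ is trace class, so this does not change the trace. There are three contributions, of which the last two occur only for $Y_+$.

*The weights.* Their logarithmic derivative is $O(|\zeta|^3)$ near $\mathcal R$, so this part of $\dot K$ is trace class. The operator $K(1+K)^{-1}$ has kernel (6) with $S$ replaced by $\Psi$. So the contribution is $\frac1{2\pi i}\int_Y\Psi(\sigma p,p)\dot N(p)$. This is the stated integral over the unipotent arcs.

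*The Szegő kernel.* Put $\varkappa_s=-\dot Q_s/Q_s$. Differentiating the jump condition of $S$ and using $H^0=0$ gives
$$\dot S(p,q)=-\frac1{2\pi i}\sum_s\varkappa_s\oint_{p'\in\gamma_s}S(p,p')S(p',q).$$
So this part of $\dot K$ is an integral of rank one operators. It converges in trace norm, because their norms have only inverse square root singularities at the transversal crossings. By (12), the contribution is $\frac1{2\pi i}\sum_s\varkappa_s\oint_{\gamma_s}(\Psi-S)(p,p)$.

*The theta constant.* The regular part of $S$ on the diagonal is $j=\sum_kv_k\,\partial_{z_k}\log\Theta[\chi](0)$. The theta series gives
$$d\log\Theta[\chi](0)=d\beta\cdot\oint_Aj+d\alpha\cdot\oint_Bj+2\pi i\,\beta\cdot d\alpha .$$
By (3), the contribution is $\frac1{2\pi i}\sum_s\varkappa_s\oint_{\gamma_s}j+2\pi i\,\beta^+\!\cdot\dot\alpha^+$.

The diagonal entries of $\mathcal J$ are $j+(\Psi-S)(p,p)$. So the last two contributions add up to the stated integral over the cuts, plus $2\pi i\,\beta^+\!\cdot\dot\alpha^+$. ∎

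*Proof of (11).* Consider the one-form $\varpi=\operatorname{tr}(\mathcal A_-U^{-1}\dot U)$. It is holomorphic off the arcs and vanishes outside $\mathcal N$. It is bounded near junctions and zeros by §4.2. It is also bounded near a free end, because $U$ is unipotent there and only the entry $\Psi(\sigma p,p)$ occurs. By Cauchy's theorem, the integral of $\varpi_{\rm left}-\varpi_{\rm right}$ over all arcs is zero.

Differentiating (14) and using (15) gives
$$\operatorname{tr}\big(\mathcal A_+J_+^{-1}\dot J_+\big)-\operatorname{tr}\big(\mathcal A_-J_-^{-1}\dot J_-\big)=\varpi_{\rm left}-\varpi_{\rm right}.$$
So the two integrals of $\operatorname{tr}(\mathcal AJ^{-1}\dot J)$ are equal.

Now substitute $\mathcal J=\mathcal A-\operatorname{diag}(\lambda)/\hbar$ in Lemma 4.2. The term $\operatorname{diag}(\lambda)$ contributes only on the cuts. The $K_0$ terms for the phases $\pm\eta$ agree by Lemma 2.2. Therefore
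$$\partial_\hbar\log\frac{\tau(Y_+;\chi^+)}{\tau(Y_-;\chi)}=2\pi i\,\beta^+\!\cdot\dot\alpha^++\frac1{2\pi i}\sum_s\frac{Z_s}\hbar\,\frac{\dot Q_s}{Q_s}=\dot W .$$
The ratio tends to $1$ as $\hbar\to0$. This proves (11), and hence Proposition 4.1. ∎

## 5. The Borel plane: proofs of Theorems A and C

For a phase $\theta$, let $\mathsf M_\theta$ be the additive monoid generated by the periods $Z_s$ of phase $\theta$. Integrating (3) term by term and applying Taylor's formula gives an expansion
$$e^{-W}f(\chi^+)=\sum_{\omega\in\mathsf M_\theta}e^{-\omega/\hbar}\,\mathcal D_\omega f(\chi),\qquad\mathcal D_0=1 .$$
Each $\mathcal D_\omega$ is a differential operator in $\chi$. Its coefficients are entire in $\chi$ and polynomial in $1/\hbar$.

It suffices to work where $\Theta[\chi](0)\ne0$. Indeed, the Taylor coefficients of $\hat\tau$ are entire in $\chi$, and every $\chi$ is the centre of a small complex disc whose boundary misses this divisor. Cauchy's formula on such discs extends all continuations and estimates across the divisor.

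**Step 1: a formula for $\hat\tau$.** Fix $R>0$ and take $L$ large. Choose cyclically ordered phases $\theta_j$, with gaps less than $\pi/8$. Include among them every phase that is not $L$-regular, and the phase of Theorem C. Put $f_j=\tau^L_{\theta_j+\eta}$.

By Lemma 2.4(i) and Proposition 4.1, for $|\arg\hbar-\theta_j|\le\pi/8$ we have
$$f_{j-1}-f_j=P_j+P_j',\qquad P_j=\sum_{\substack{\omega\in\mathsf M_{\theta_j}\\0<|\omega|\le2R}}e^{-\omega/\hbar}\mathcal D_\omega f_j,\qquad P'_j=O(e^{-R/|\hbar|}).$$
Let $V_j$ be the sector $\theta_j\le\arg\hbar\le\theta_{j+1}$. Choose points $u_k$ on the rays $\theta_k$, with a common small modulus. Subtracting from the $f_j$ the Cauchy integrals of their jumps leaves a bounded single-valued function. So on $V_j$ we get the Cauchy–Heine formula
$$f_j(\hbar)=f_*(\hbar)-\sum_k\frac1{2\pi i}\int_0^{u_k}\frac{(P_k+P'_k)(u)}{u-\hbar}\,du,\tag{16}$$
with $f_*$ holomorphic at $0$.

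Expanding $1/(u-\hbar)$ shows that the $f_j$ have a common Gevrey-1 asymptotic expansion. By Proposition 3.1 it is $\tilde\tau$. Hence
$$\hat\tau(\xi)=\hat f_*(\xi)-\sum_k\frac1{2\pi i}\int_0^{u_k}e^{\xi/u}(P_k+P_k')(u)\,\frac{du}u,\tag{17}$$
where $\hat f_*$ is entire.

**Step 2: the principal branch.** In (17), the integrals of the $P'_k$ are holomorphic for $|\xi|<R$.

If $P_k\neq0$, let $\omega_k$ be the smallest period $Z_s$ of phase $\theta_k$. The path in the integral of $P_k$ may leave $0$ in any direction $\psi\in(\theta_k+\eta-\frac\pi2,\ \theta_k+\frac\pi2)$. The integral then converges for $\operatorname{Re}\big((\omega_k-\xi)e^{-i\psi}\big)>0$. So it is holomorphic outside the thin sector $\theta_k\le\arg(\xi-\omega_k)\le\theta_k+\eta$.

Letting $\eta\to0$ and then $R\to\infty$ shows that $\hat\tau$ is holomorphic on $\mathbb C\setminus\bigcup_s[1,\infty)Z_s$. We call this function the principal branch.

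**Step 3: proof of Theorem C.** Let $|T|<R$ and $\vartheta=\arg T\in(\theta_j+\eta,\theta_{j+1})$. In (16), turn the path for each $P_k$ away from $V_j$ until it leaves $0$ at an angle of at least $\pi/2$ from $\vartheta$. Step 2 allows this. Turn the paths for $P'_j$ and $P'_{j+1}$ slightly away from $V_j$. Now insert
$$\frac1{u-\hbar}=\frac1{u\hbar}\int_0^Te^{-\xi/\hbar+\xi/u}\,d\xi+\frac{e^{-T/\hbar+T/u}}{u-\hbar}.$$
All the integrals converge absolutely. Comparing with (17) gives
$$f_j=\mathcal L^T\tilde\tau+O(|e^{-T/\hbar}|)\quad\text{on }V_j.\tag{18}$$
Apply (18) in the two sectors adjacent to the ray $\theta$, with $2R$ in place of $R$ in Step 1. Then Lemma 2.4(i) and Proposition 4.1 give Theorem C.

**Step 4: crossing a cut.** Take $|T|$ close to $R$, and substitute (18) into the integral of $P_j$ in (17). Let $\hat{\mathcal D}_\omega$ be $\mathcal D_\omega$ with $1/\hbar$ replaced by $\partial_\xi$. Up to a function holomorphic for $|\xi|<R/2$, the term indexed by $\omega$ contributes
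$$-\hat{\mathcal D}_\omega\ \frac1{2\pi i}\int_0^T\frac{\hat\tau(t)\,e^{(\xi-\omega-t)/u_j}}{t-(\xi-\omega)}\,dt .$$
This is holomorphic off the segment $\omega+[0,T]$, which leaves the ray $\theta_j$ on the counterclockwise side. Its jump across that segment, left minus right, is $-\hat{\mathcal D}_\omega\hat\tau(\xi-\omega)$.

Hence the principal branch continues from the clockwise side across the ray, at every point $\xi_0\notin\mathsf M_{\theta_j}$ of the ray. On the counterclockwise side this continuation equals
$$\sum_{\omega\in\mathsf M_{\theta_j}\cap[0,\xi_0]}\hat{\mathcal D}_\omega\hat\tau(\xi-\omega),\tag{19}$$
where $\hat\tau$ is the principal branch. The relation is triangular, because $\mathcal D_0=1$. By induction on $|\xi_0|$, the principal branch also continues across the ray in the opposite direction, by a formula of the same shape.

**Step 5: endless continuation.** Say that a germ at $\xi$ has *level at most* $\ell$ if it is a finite sum of germs $\hat{\mathcal D}\hat\tau(\xi-\omega)$ with the following properties.

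- $\hat{\mathcal D}$ is a differential operator in $(\xi,\chi)$ whose coefficients are entire functions of $\chi$.
- $\hat\tau$ is the principal branch, or one of its two boundary germs on a cut.
- $\omega=Z_{s_1}+\dots+Z_{s_r}$ with $r\ge0$ and $\sum_i|Z_{s_i}|+|\xi-\omega|\le\ell$.

The initial germ has level $0$. Moving along a path raises the level by at most the length travelled. Rewriting a term by (19) does not raise the level, because each new shift lies on the segment $[0,\xi-\omega]$.

A term can be singular only where $\xi-\omega$ is a nonzero element of some $\mathsf M_\theta$, and this forces $\xi\in\Lambda_\ell$. For bounded $\ell$, only finitely many shifts and cuts occur. So all terms of level at most $\ell$ extend to a common disc around any point outside $\Lambda_\ell$. The continuation therefore proceeds along the whole path. This proves Theorem A for $\tilde\tau$, and by (1) for $e^{\tilde F}$.

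It remains to take the logarithm. This preserves holomorphy on a star-shaped domain, by the usual bounds for convolutions along segments. It also preserves continuability along the stated paths. Indeed, Kamimoto and Sauzin [KaS] prove that substitution into a convergent power series replaces a filtered set of singularities by its closure under addition, and here $\Lambda_\ell+\Lambda_{\ell'}\subset\Lambda_{\ell+\ell'}$. ∎

## 6. Proofs of Theorem B and the corollaries

**Proof of Theorem B.** All phases $\vartheta$ near $\theta$ are free of saddle connections. By Lemma 2.4(i), the functions $\tau^\infty_\vartheta$ glue to one holomorphic function on an infinite sector of opening greater than $\pi$, bisected by $\theta$.

Take $L$ so small that every phase is $L$-regular. The functions $\tau_\vartheta^L$ then have exponentially small differences. By the argument of (16), they have the Gevrey-1 expansion $\tilde\tau$. By Lemmas 2.3 and 2.4(i), the glued function is exponentially close to them on closed subsectors, so it has the same Gevrey-1 expansion.

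Apply the Watson–Nevanlinna theorem [So] on each disc $\operatorname{Re}(e^{i\theta}/\hbar)>\varepsilon$. It shows that $\hat\tau$ is $O(e^{2\varepsilon|\xi|})$ along the ray for every $\varepsilon>0$, and that $\mathcal L_\theta\tilde\tau=\tau^\infty_\theta$ on the half-plane. The bounds extend across the theta divisor as in §5. So $\mathcal L_\theta\tilde\tau$ is entire in $\chi$. By (1), $e^{\tilde F}$ is Borel summable, and hence so is $\tilde F$.

For the correlators, choose local coordinates $z_i$ at the $p_i$ and put
$$d\Xi_u=\sum_iu_i\,\omega_{0,2}(\cdot,p_i)/dz_i .$$
Replace $S(p,q)$ by $e^{\Xi_u(p)-\Xi_u(q)}S(p,q)$. The new factor is holomorphic and bounded near $Y\cup\sigma Y$, so Lemmas 2.3 and 2.4 still hold. In Proposition 3.1, $\Xi$ is shifted by $\Xi_u$, and (10) gives $\langle\Xi_u,\omega\rangle=\sum_iu_i\,\omega(p_i)/dz_i$.

Take $L$ less than the distance from the $p_i$ to $\mathcal R$. The argument above then applies, locally uniformly in $u$. Integrate over $\beta$ at $\alpha=0$, take the logarithm, and apply $\partial_{u_1}\cdots\partial_{u_n}$ at $u=0$. ∎

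**Proof of Corollary D.** By Theorem B, $\mathcal L_\theta\tilde\tau(0,\beta)$ is entire and $1$-periodic in $\beta$. So its Fourier series converges for every $\beta\in\mathbb C$. Its Fourier coefficients are the Borel sums of the Fourier coefficients of $\tilde\tau$. This proves convergence.

In the coordinates $\zeta$, the kernel (6) is holomorphic in $t$, and its bounds are locally uniform in $t$. So the summation is locally uniform in $t$. It therefore commutes with $\partial_t$, with $\partial_\beta$ and with products.

Iwaki [Iw, Main Theorem] proved that the formal series $\tau_{\rm I}$ solves the bilinear equation. After the prefactor $e^{F_0/\hbar^2+F_1}$ is removed, this is a polynomial differential identity for the power series $\tilde\tau(0,\beta)$, with $\beta$ an independent variable. In it, $\hbar\,d/dt$ acts as $\hbar\partial_t+\frac1{2\pi i}(\partial_t\partial_\nu F_0)\partial_\beta$. The Borel sum satisfies the same identity for all $\beta$. Now substitute the value of $\beta$ from §1.3. ∎

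**Proof of Corollary E.** Take $R>|Z_s|$ in (16). The coefficient of $\hbar^N$ in $\tilde\tau$ is
$$O(C^N)-\sum_k\frac1{2\pi i}\int_0^{u_k}(P_k+P'_k)(u)\,u^{-N-1}\,du .$$
All terms other than those with $\omega=\pm Z_s$ contribute $O(N!\,R_1^{-N})$ for some $R_1>|Z_s|$.

To first order, $\log Q_s=-X_s$. So by (3), the term with $\omega=Z_s$ is
$$\frac{X_s}{2\pi i}\Big(\frac{Z_s}u\,\Theta[\chi](0)+O(1)\Big).$$
At $\alpha=0$ it contributes
$$\frac{N!}{4\pi^2Z_s^N}\Big(\epsilon_s(-1)^{m\cdot n}e^{2\pi in\cdot\beta}\,\Theta[0,\beta](0)+O(1/N)\Big).$$
The average of $e^{2\pi in\cdot\beta}\Theta[0,\beta](0)$ over $\beta\in[0,1]^{\hat g}$ is $e^{i\pi n\cdot\Pi n}$. For $N=2g-2$, the term with $\omega=-Z_s$ has the same average.

By (1), this proves the formula for the coefficients of $e^{\tilde F}$. For coefficients of this factorial growth, taking the logarithm changes the $N$-th coefficient by a relative amount $O(1/N)$ [Be]. ∎

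## References

- [ABDKS] A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, *KP integrability of non-perturbative differentials*, preprint (2024).
- [Be] E. Bender, *An asymptotic expansion for the coefficients of some formal power series*, J. London Math. Soc. 9 (1975).
- [BEG] G. Borot, B. Eynard, A. Giacchetto, *The factorial growth of topological recursion*, arXiv:2409.17838.
- [BK] M. Bertola, D. Korotkin, *Tau-functions and monodromy symplectomorphisms*, Comm. Math. Phys. 388 (2021).
- [BS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).
- [DOSS] P. Dunin-Barkowski, N. Orantin, S. Shadrin, L. Spitz, *Identification of the Givental formula with the spectral curve topological recursion procedure*, Comm. Math. Phys. 328 (2014).
- [EGMO] B. Eynard, E. Garcia-Failde, O. Marchal, N. Orantin, *Quantization of classical spectral curves via topological recursion*, Comm. Math. Phys. 405 (2024).
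- [EM] B. Eynard, M. Mariño, *A holomorphic and background independent partition function for matrix models and topological strings*, J. Geom. Phys. 61 (2011).
- [EO] B. Eynard, N. Orantin, *Invariants of algebraic curves and topological expansion*, Commun. Number Theory Phys. 1 (2007).
- [Ey] B. Eynard, *Invariants of spectral curves and intersection theory of moduli spaces of complex curves*, Commun. Number Theory Phys. 8 (2014).
- [Fa] J. Fay, *Theta functions on Riemann surfaces*, Lecture Notes in Math. 352 (1973).
- [GM] J. Gu, M. Mariño, *Exact multi-instantons in topological string theory*, SciPost Phys. 15 (2023).
- [GMN] D. Gaiotto, G. Moore, A. Neitzke, *Spectral networks*, Ann. Henri Poincaré 14 (2013).
- [Gu] J. Gu, *BPS invariants from resurgent topological string*, arXiv:2611.15480.
- [HN] Q. Hao, A. Neitzke, *A new construction of $c=1$ Virasoro blocks*, arXiv:2407.04483.
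- [IK] K. Iwaki, O. Kidwai, *Topological recursion and uncoupled BPS structures I, II*, Adv. Math. 398 (2022); Comm. Math. Phys. 399 (2023).
- [IM] K. Iwaki, M. Mariño, *Resurgent structure of the topological string and the first Painlevé equation*, SIGMA 20 (2024), 028.
- [IT] K. Iwaki, N. Tamarin, *Resurgence and modularity in the first Painlevé equation*, arXiv:2610.38584.
- [Iw] K. Iwaki, *2-parameter $\tau$-function for the first Painlevé equation*, Comm. Math. Phys. 377 (2020), arXiv:1902.06439.
- [Jo] D. Johnson, *Spin structures and quadratic forms on surfaces*, J. London Math. Soc. 22 (1980).
- [KaS] S. Kamimoto, D. Sauzin, *Iterated convolutions and endless Riemann surfaces*, arXiv:1610.05453.
- [Ko] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).
- [KS] V. Kac, A. Schwarz, *Geometric interpretation of the partition function of 2D gravity*, Phys. Lett. B 257 (1991).
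- [MO] O. Marchal, N. Orantin, *Isomonodromic deformations of a rational differential system and reconstruction with the topological recursion: the $\mathfrak{sl}_2$ case*, J. Math. Phys. 61 (2020).
- [P6] *Borel summation, exact WKB and the direct monodromy problem for the six Painlevé equations*, arXiv:2612.07304.
- [So] A. Sokal, *An improvement of Watson's theorem on Borel summability*, J. Math. Phys. 21 (1980).
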